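# Explicit points on spheres with asymptotically minimal $L^2$ cap discrepancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beltrán, Marzo and Ortega-Cerdà constructed explicit point sets on $\mathbb S^2$ whose Riesz energy deficit, for $0<\alpha<2$, is optimal up to a constant factor. We construct explicit sets on every $\mathbb S^d$ and determine their deficit asymptotically. For $d=2,8,24$ we deduce from universal optimality that they are optimal up to a factor $1+o(1)$. This gives the constant conjectured by Brauchart, Hardin and Saff, and hence the asymptotics of the minimal $L^2$ cap discrepancy. In every dimension we also give one explicit infinite sequence whose initial segments all have optimal order. Finally, an explicit recursion gives optimal-order integration error in all Sobolev spaces at once and converges to spherical $t$-designs with $O(t^d)$ points.

## 1. Introduction

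Let $d\ge2$. Let $S=\mathbb S^d\subset\mathbb R^{d+1}$ have area $\omega$ and normalized measure $\sigma$. A configuration is a finite multiset. For an $N$-point configuration $X\subset S$, $0<\alpha<2$ and $s>d/2$, put
$$\mathcal D_\alpha(X)=N^2\iint|x-y|^\alpha\,d\sigma\,d\sigma-\sum_{x,y\in X}|x-y|^\alpha,\qquad e_s(X)=\sup_{\|f\|_{H^s}\le1}\Big|\frac1N\sum_{x\in X}f(x)-\int f\,d\sigma\Big|.$$
By Stolarsky's principle [St], the $L^2$ cap discrepancy $D_{L^2}(X)$ is a dimensional constant times $N^{-1}\mathcal D_1(X)^{1/2}$. For $d=2$, in the normalization of [BMO], the constant is $1/2$.

### 1.1 Previous results

**Order.** It is known that $\min\mathcal D_\alpha\asymp N^{1-\alpha/d}$ [St, Be, Wa] and $\min e_s\asymp N^{-s/d}$ [BSSW]. The first result was recently extended to homogeneous manifolds [BGHM].

**Explicit points.** The best previous result is that of Beltrán, Marzo and Ortega-Cerdà [BMO]. Their sets on $\mathbb S^2$ satisfy $\mathcal D_\alpha\le C_\alpha N^{1-\alpha/2}$ with an unspecified constant, and $e_s\le C_sN^{-s/2}$ for $1<s<2$. Brauchart and Dick [BD] conjectured that $(0,m,2)$-nets and $(0,2)$-sequences lifted to $\mathbb S^2$ have $D_{L^2}=O(N^{-3/4})$.

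**Existence results.** Spherical $t$-designs with $O(t^d)$ points have $e_s$ of optimal order for all $s$. Their existence was proved by degree theory [BRV]. For $d/2<s<d$, Wu and Zhuang [WZ] proved that nested configurations of optimal order exist along geometrically growing values of $N$.

**The constant.** Let $\Lambda_2,\Lambda_8,\Lambda_{24}$ be the hexagonal, $E_8$ and Leech lattices, scaled to covolume one. Let $\zeta_\Lambda(z)$ be the analytic continuation of $\sum_{v\in\Lambda\setminus0}|v|^{-z}$. Brauchart, Hardin and Saff [BHS] (see also [Br]) conjectured that, in these dimensions,
$$\min_{\#X=N}\mathcal D_\alpha(X)\sim-\zeta_{\Lambda_d}(-\alpha)\,\omega^{\alpha/d}N^{1-\alpha/d}.\tag{1}$$
Lower bounds with smaller constants appear in [BB]. The logarithmic analogue on $\mathbb S^2$ follows from [BS] and [O2]. For constructions at other exponents on $\mathbb S^2$, see [Ka] (logarithmic) and [Ste] ($\alpha=-2$). To our knowledge, neither inequality in (1) was known.

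### 1.2 Two constructions

For $\theta\in[0,\pi]^{d-1}\times[0,2\pi]$, let $\Psi(\theta)\in S$ be the point with polar coordinates $\theta$:
$$\Psi_k=\sin\theta_1\cdots\sin\theta_{k-1}\cos\theta_k\quad(k\le d),\qquad\Psi_{d+1}=\sin\theta_1\cdots\sin\theta_d.$$
Under $\sigma$ the angles are independent, and $\theta_k$ has density proportional to $\sin^{d-k}\theta_k$. Let $F_k$ be its distribution function, and set
$$\Phi(u)=\Psi\big(F_1^{-1}(u_1),\dots,F_d^{-1}(u_d)\big),\qquad u\in[0,1]^d.$$
The map $\Phi$ sends Lebesgue measure to $\sigma$ and is a diffeomorphism of $(0,1)^d$ onto an open set. Its partial derivatives are orthogonal, so $A(u)=\operatorname{diag}(|\partial_1\Phi(u)|,\dots,|\partial_d\Phi(u)|)$ has determinant $\omega$. For $d=2$, $\Phi$ is Lambert's equal-area map. Throughout,
$$h=(\omega/N)^{1/d}.$$

**The lifted Halton sequence.** If $n=\sum_j n_jb^j$ in base $b$, put $\phi_b(n)=\sum_jn_jb^{-j-1}$. With $b_1,\dots,b_d$ the first $d$ primes, define
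$$z_n=\Phi\big(\phi_{b_1}(n),\dots,\phi_{b_d}(n)\big),\qquad Z_N=\{z_1,\dots,z_N\}.$$

**Lattice patchworks.** A lattice $\Lambda\subset\mathbb R^d$ of covolume one is *admissible* if $\inf_{v\in\Lambda\setminus0}|v_1\cdots v_d|>0$. For example,
$$(4\sqrt3)^{-1/2}\big\{(a+b\sqrt3,\ a-b\sqrt3):a,b\in\mathbb Z,\ a\equiv b\bmod2\big\}$$
is an admissible copy of $\Lambda_2$. Lemma 3 gives admissible copies of $\mathbb Z^d$, $\Lambda_8$ and $\Lambda_{24}$.

Let $J=\lceil\log(N+1)\rceil$. Divide the unit cube into $J^d$ open cubes $q$ of side $1/J$, called *cells*, with centres $c_q$. Put
$$\Lambda^q=hA(c_q)^{-1}\Lambda,\qquad Y=\bigcup_q\Phi(q\cap\Lambda^q).$$
We will see that $\#Y=N+O(J^{2d})$. Define the $N$-point set $X_N(\Lambda)$ by deleting the lexicographically last surplus points of $Y$, or by adding the first points $z_n$ not already in $Y$.

### 1.3 New results

**Theorem 1 (sharp constant).** Let $0<\alpha<2$.

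(a) For every $d\ge2$ and every admissible $\Lambda$,
$$\mathcal D_\alpha(X_N(\Lambda))=\big(-\zeta_\Lambda(-\alpha)\,\omega^{\alpha/d}+o(1)\big)N^{1-\alpha/d}.$$

(b) For $d\in\{2,8,24\}$, formula (1) holds. Thus the sets $X_N(\Lambda_d)$, which do not depend on $\alpha$, minimize every $\mathcal D_\alpha$ up to a factor $1+o(1)$.

In particular, on $\mathbb S^2$ both $D_{L^2}(X_N(\Lambda_2))$ and the minimal discrepancy are asymptotic to
$$\sqrt{-\tfrac12\sqrt\pi\,\zeta_{\Lambda_2}(-1)}\;N^{-3/4}\approx0.4468\,N^{-3/4}.$$

Part (b) uses the following universal optimality theorem. Write $\Theta_\Lambda(R)=\sum_{v\in\Lambda}e^{-|v|^2/R^2}$.

> **(UO)** Let $d\in\{2,8,24\}$ and $R>0$, and let $\mathcal C\subset\mathbb R^d$ be a periodic configuration of density one. Then the mean over $x\in\mathcal C$ of $\sum_{y\in\mathcal C}e^{-|x-y|^2/R^2}$ is at least $\Theta_{\Lambda_d}(R)$.

For $d=8,24$ this is due to Cohn, Kumar, Miller, Radchenko and Viazovska [CKMRV]. For $d=2$ it is proved in the recent preprint [O1]. Only the lower bound in (b) for $d=2$ depends on that preprint.

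**Theorem 2 (one sequence, every dimension).** For all $d\ge2$ and $N\ge1$,
$$\mathcal D_\alpha(Z_N)\le C_{d,\alpha}N^{1-\alpha/d}\quad(0<\alpha<2),\qquad e_s(Z_N)\le C_{d,s}N^{-s/d}\quad(d/2<s<d).$$
In particular $D_{L^2}(Z_N)\asymp N^{-1/2-1/(2d)}$. The same bounds hold for the image under $\Phi$ of any $(t,m,d)$-net, or of any initial segment of a $(t,d)$-sequence, with constants depending also on $t$ and the base.

This proves the conjecture of [BD]. No infinite sequence satisfies the bound on $e_s$ for all $N$ when $s>d$. Indeed, $Ne_s$ would tend to zero, whereas adding a point $x$ changes the unnormalized error functional by $\delta_x-\sigma$, whose norm is a positive constant.

**Theorem 3 (every smoothness).** For each $d\ge2$, the recursion of Section 7, started from $Z_N$, produces $N$-point configurations $Z_N^k$ with the following properties.

(a) If $k\ge\log^2N$, then $e_s(Z_N^k)\le C_{d,s}N^{-s/d}$ for every $s>d/2$.

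(b) As $k\to\infty$, the points converge at rate $2^{-k}$ to a spherical $\lfloor c_dN^{1/d}\rfloor$-design, where $c_d>0$ depends only on $d$.

Each step takes $N^{O(1)}$ arithmetic operations and evaluations of elementary functions.

Part (b) makes the existence theorem of [BRV] constructive. We do not compute $c_d$ numerically.

**Notation.** We write $B(p,r)=\{x\in S:|x-p|\le r\}$ and $\lambda(v)=\log(e+v)$. The space of polynomials of degree at most $L$ on $S$ is $\Pi_L$. Implied constants may depend on $d,\alpha,s,\Lambda$, but never on $N$.

## 2. Counting points in boxes

A *box* is a product of bounded intervals of any type. For a configuration $U\subset[0,1]^d$ and a box $Q\subset[0,1]^d$, put
$$\operatorname{disc}(Q)=\#(U\cap Q)-N|Q|.$$
We need bounds in terms of $N|Q|$ rather than $N$. The first lemma is a local form of Halton's argument [Ha].

**Lemma 1.** For the $N$-point configurations in the cube that occur in Theorem 2, $|\operatorname{disc}(Q)|\lesssim\lambda(N|Q|)^d$.

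*Proof.* Call $\prod_k[a_kb_k^{-j_k},(a_k+1)b_k^{-j_k})$ an elementary box. By the Chinese remainder theorem, the indices of the Halton points in such a box form one residue class modulo $\prod b_k^{j_k}$. So $|\operatorname{disc}|\le1$ on elementary boxes. For nets and $(t,d)$-sequences in base $b$, take all $b_k=b$; their definition gives $|\operatorname{disc}|\le b^t$ on elementary boxes.

Let $Q=\prod I_k$ have positive volume, and put $v=N|Q|$ and $\varepsilon=1/(2+v)$. Round $I_k$ inwards and outwards to the coarsest $b_k$-adic grid of mesh at most $\varepsilon|I_k|$. Each rounded interval is a disjoint union of $O(\lambda(v))$ $b_k$-adic intervals, with at most $2b_k$ of each length. We obtain boxes $Q^-\subset Q\cap[0,1)^d\subset Q^+$ with
$$|\operatorname{disc}(Q^\pm)|\lesssim\lambda(v)^d,\qquad N|Q^+\setminus Q^-|\lesssim\varepsilon v\le1.$$
This proves the bound. Boxes of volume zero are handled by enlarging them slightly. ∎

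The next lemma is a weak form of a theorem of Skriganov [Sk].

**Lemma 2.** If $\Lambda$ is admissible, then $\big|\#(\Lambda\cap Q)-|Q|\big|\lesssim\lambda(|Q|)^d$ for every box $Q\subset\mathbb R^d$.

*Proof.* Let $T$ range over positive diagonal matrices of determinant one. By admissibility, the lattices $T\Lambda$ are uniformly separated. By Mahler's compactness theorem, so are their duals.

Call a smooth function on $\mathbb R$ a *bump of size $\ell$* if it is supported in an interval of length $\ell$ and its $j$th derivative is $O(\ell^{-j})$ for $0\le j\le d+1$. If $g$ is a tensor product of $d$ bumps of any sizes, then
$$\Big|\sum_{v\in\Lambda}g(v)-\int g\Big|\lesssim1.\tag{2}$$
To see this, apply a suitable $T$ so that all sizes equal $\ell$. If $\ell\le1$, both terms are $O(1)$. If $\ell>1$, Poisson summation bounds the difference by a constant times $\sum_{\xi\ne0}\ell^d(\ell|\xi|)^{-d-1}\lesssim1$, where $\xi$ runs over the dual lattice.

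As before, we may assume $Q=\prod I_k$ has positive volume. Choose $\varepsilon=2^{-m}\le1/8$ with $\varepsilon\asymp1/(1+|Q|)$. Let $\varphi_\delta$ be the dilates of a smooth probability density on $[-1,1]$. Enlarge or shrink $I_k$ by $\delta=\varepsilon|I_k|$ at each end to get $I_k^\pm$, and put $g_k^\pm=1_{I_k^\pm}*\varphi_\delta$. Then $0\le g_k^-\le1_{I_k}\le g_k^+$.

The identity $\varphi_\delta=\varphi_{2^m\delta}+\sum_{j=0}^{m-1}(\varphi_{2^j\delta}-\varphi_{2^{j+1}\delta})$ writes $g_k^\pm$ as a sum of $2m+1$ bumps, since each difference contributes one bump at each endpoint. By (2), the lattice sum of $\bigotimes_k g_k^\pm$ differs from its integral by $O(m^d)$. That integral is $(1\pm2\varepsilon)^d|Q|=|Q|+O(1)$. ∎

**Lemma 3.** A lattice of covolume one whose Gram matrix is proportional to a rational matrix has an admissible isometric copy.

*Proof.* Rescale so that the Gram matrix is rational. Choose an orthogonal basis $f_1,\dots,f_d$ of $\mathbb Q\Lambda$ and put $f=\sum f_i$. Define a symmetric operator by $T_\tau f_i=if_i+\tau\langle f_i,f\rangle f$. Its characteristic polynomial is
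$$\prod_i(z-i)-\tau\sum_i|f_i|^2\prod_{j\ne i}(z-j).$$
This is linear in $\tau$ with coprime coefficients, so it is irreducible in $\mathbb Q[z,\tau]$. By Hilbert's irreducibility theorem, it is irreducible in $\mathbb Q[z]$ for some integer $\tau$, which a finite search finds.

Fix this $\tau$. The eigenvalues are real, distinct and conjugate. Take an eigenvector $w_1$ whose coordinates in the basis $(f_i)$ lie in the field generated by its eigenvalue. Its conjugates $w_1,\dots,w_d$ form an orthogonal eigenbasis.

For $v\in\Lambda$, the numbers $\langle v,w_k\rangle$ are conjugate. Their product is therefore a rational number with bounded denominator. It vanishes only if they all vanish, that is, if $v=0$. So $\Lambda$ is admissible in the frame $w_k/|w_k|$. ∎

## 3. From boxes to the sphere

Given a configuration $X$ and an integer $N$, put $\nu=\sum_{x\in X}\delta_x-N\sigma$. For $g$ smooth near $S$ in $\mathbb R^{d+1}$, write
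$$[g]_r(x)=\max_{0\le j\le d}r^j|\nabla^jg(x)|.$$
For $0<r\le1$ define
$$\Delta(p,r)=\sup\Big\{\Big|\int g\,d\nu\Big|:\ g=0\text{ on }S\setminus B(p,r),\ \ [g]_r\le1\text{ on }S\Big\},$$
and let $E(r)=\|\Delta(\cdot,r)\|_{L^2(\sigma)}$.

The next lemma is the main geometric step. It is a local Koksma–Hlawka inequality that stays uniform at the singularities of $\Phi$.

**Lemma 4.** For $p\in S$ and $0<r\le1$ there is a set $\Omega(p,r)\subset[0,1]^d$, a union of at most two disjoint boxes, with the following properties.

(a) $\Phi^{-1}(B(p,r))\subset\Omega(p,r)$ and $|\Omega(p,r)|\lesssim r^d$.

(b) If $X=\Phi(U)$, then $\Delta(p,r)\lesssim\sup\{|\operatorname{disc}(Q)|:Q\subset\Omega(p,r)\text{ a box}\}$.

(c) Let $W(r)$ be the set of $p$ for which $\Omega(p,r)$ is not contained in one cell. Then $\sigma(W(r))\lesssim Jr$.

*Proof.* Write $p=\Psi(\theta^0)$. Set $\rho_0=1$ and
$$\rho_k=\sin\theta_1^0\cdots\sin\theta_k^0\quad(k<d),\qquad\delta_k=\min(1,r/\rho_{k-1})\quad(k\le d),$$
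with $\delta_k=1$ if $\rho_{k-1}=0$. Let $\widetilde\Omega$ be the set of $\theta$ with $|\theta_k-\theta_k^0|\le\pi\delta_k$ for all $k$, where the last difference is taken modulo $2\pi$. It is a union of at most two disjoint boxes. Let $\Omega(p,r)$ be its image under $(F_1,\dots,F_d)$, a map that takes boxes to boxes.

Put $a_k=\sin\theta_k^0+\delta_k$ for $k<d$. Then $\sin\theta_k\le\pi a_k$ on $\widetilde\Omega$. Since $(\rho_{k-1}+r)\delta_k\le2r$, we have $(\rho_{k-1}+r)a_k\le\rho_k+3r$. By induction $a_1\cdots a_k\le3^k(\rho_k+r)$, and hence
$$a_1\cdots a_{m-1}\,\delta_m\lesssim r\qquad(1\le m\le d).\tag{3}$$

(a) Let $x=\Psi(\theta)\in B(p,r)$. The vectors $(x_k,\dots,x_{d+1})$ and $(p_k,\dots,p_{d+1})$ differ by at most $r$, and the second has length $\rho_{k-1}$. If $\delta_k<1$, both are nonzero and the angle between them is at most $\arcsin\delta_k$. For $k<d$, their angles with the first axis are $\theta_k$ and $\theta_k^0$. For $k=d$, their arguments are $\theta_d$ and $\theta_d^0$. Thus the $k$th condition defining $\widetilde\Omega$ holds. If $\delta_k=1$, it is vacuous.

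The density of $\sigma$ in the angles is a constant times $\prod_{m=1}^d\sin\theta_1\cdots\sin\theta_{m-1}$. By (3),
$$|\Omega(p,r)|\lesssim\prod_{m=1}^da_1\cdots a_{m-1}\delta_m\lesssim r^d.$$

(b) For $T\subset\{1,\dots,d\}$ write $\partial_T=\prod_{k\in T}\partial_{\theta_k}$. If $T$ has largest element $m$, the formula for $\Psi$ gives
$$|\partial_T\Psi|\le\prod_{k<m,\ k\notin T}\sin\theta_k.$$
By (3), $|\partial_T\Psi|\prod_{k\in T}\delta_k\lesssim r$ on $\widetilde\Omega$.

Let $g$ be as in the definition of $\Delta$, and let $H=g\circ\Psi$. The chain rule expresses $\partial_TH$ as the sum of $\nabla^jg[\partial_{T_1}\Psi,\dots,\partial_{T_j}\Psi]$ over the partitions $\{T_1,\dots,T_j\}$ of $T$. Therefore
$$|\partial_TH|\prod_{k\in T}\delta_k\lesssim1\quad\text{on }\widetilde\Omega.\tag{4}$$
On each box $\prod_k[\xi_k,\xi_k']$ of $\widetilde\Omega$, the fundamental theorem of calculus gives
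$$H(\theta)=\sum_T\int_{\prod_{k\in T}[\xi_k,\xi_k']}\partial_TH(\tau_T,\xi_{T^c})\,1\{\theta_k\ge\tau_k\text{ for all }k\in T\}\,d\tau_T.$$
By (a), $H$ vanishes outside $\widetilde\Omega$. So $H$ is a superposition of indicators of boxes contained in $\widetilde\Omega$, and by (4) the total absolute weight is $O(1)$. This proves (b).

(c) If $p\in W(r)$, some $\theta_k^0$ is within $\pi r/\rho_{k-1}$ of one of the $J+1$ numbers $F_k^{-1}(j/J)$. The angle $\theta_k^0$ has bounded density and is independent of $\rho_{k-1}$. This event therefore has measure $\lesssim Jr\int\rho_{k-1}^{-1}\,d\sigma$. The integral is finite because the density of each $\theta_i$ with $i<d$ contains a factor $\sin\theta_i$. ∎

We record three standard tools.

**Partition of unity.** Fix a smooth radial function $0\le\chi\le1$, supported in the unit ball of $\mathbb R^{d+1}$ and equal to one on the ball of radius $1/2$. For $x\in S$, the integral $\int\chi((x-p)/r)\,d\sigma(p)$ is a constant comparable to $r^d$. Splitting a smooth $f$ accordingly gives
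$$\Big|\int f\,d\nu\Big|\lesssim r^{-d}\int\Delta(p,r)\sup_{B(p,r)}[f]_r\,d\sigma(p)\qquad(0<r\le1).\tag{5}$$

**Localized kernels.** Let $\mathcal Z_\ell(x\cdot y)$ be the reproducing kernel of the spherical harmonics of degree $\ell$. Let $\eta$ be smooth on $[0,\infty)$, supported in $[0,2]$ and constant on $[0,1/2]$. For an integer $L\ge1$ put
$$K_{L,\eta}(x,y)=k(x\cdot y)=\sum_\ell\eta(\ell/L)\mathcal Z_\ell(x\cdot y).$$
The localization theorem [DX, §2.6] states that, for all $j,m\ge0$,
$$|k^{(j)}(\cos\vartheta)|\le CL^{d+2j}(1+L\vartheta)^{-m}\qquad(0\le\vartheta\le\pi).$$
Here $C$ depends only on $d,j,m$ and bounds for finitely many derivatives of $\eta$.

We extend polynomials from $S$ homogeneously of degree zero, so that $\nabla$ is their tangential gradient. On $S$, the gradient of $x\mapsto x\cdot y/|x|$ is $O(|x-y|)$, and its higher derivatives are bounded. The chain rule gives
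$$[K_{L,\eta}(\cdot,y)]_{1/L}(x)\lesssim M_L(x,y):=L^d(1+L|x-y|)^{-d-1}.\tag{6}$$
Note that $\int M_L(x,y)\,d\sigma(y)\lesssim1$, and that $M_L$ changes by a bounded factor when $x$ moves by $O(1/L)$.

**Polynomials.** From now on, $\eta$ is a fixed such function with $\eta=1$ on $[0,1]$. Then $K_{L,\eta}$ reproduces every $P\in\Pi_L$. By (6),
$$\sup_{B(p,1/L)}[P]_{1/L}\lesssim\int M_L(p,y)|P(y)|\,d\sigma(y).$$
The operator with kernel $M_L$ is uniformly bounded on $L^1$ and $L^2$. So (5) gives, for $P\in\Pi_L$,
$$\Big|\int P\,d\nu\Big|\lesssim L^dE(1/L)\,\|P\|_2,\qquad\Big|\int P\,d\nu\Big|\lesssim L^d\sup_p\Delta(p,1/L)\,\|P\|_1.\tag{7}$$

## 4. Optimal order: proof of Theorem 2

Assume $\#X=N$, so that $\nu(S)=0$. Define
$$G(r)=\iint e^{-|x-y|^2/r^2}\,d\nu(x)\,d\nu(y).$$
Gaussians are positive definite, so $G\ge0$. The integral $\int e^{-|x-y|^2/r^2}\,d\sigma(y)$ does not depend on $x\in S$, and is asymptotic to $\pi^{d/2}r^d/\omega$ as $r\to0$. Thus, for fixed $R>0$,
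$$\frac{G(Rh)}N=\frac1N\sum_{x,y\in X}e^{-|x-y|^2/(Rh)^2}-\pi^{d/2}R^d+o(1).\tag{8}$$

Rotation invariance also gives $\mathcal D_\alpha(X)=-\iint|x-y|^\alpha\,d\nu\,d\nu$. Moreover,
$$|x|^\alpha=\beta_\alpha\int_0^\infty\big(1-e^{-|x|^2/r^2}\big)r^{\alpha-1}\,dr,\qquad\beta_\alpha=\frac{\alpha}{\Gamma(1-\alpha/2)}.$$
Hence
$$\frac{\mathcal D_\alpha(X)}{\omega^{\alpha/d}N^{1-\alpha/d}}=\beta_\alpha\int_0^\infty\frac{G(Rh)}N\,R^{\alpha-1}\,dR.\tag{9}$$

Call a family of $N$-point configurations *regular* if, for some fixed $\kappa\ge0$,
$$E(r)\lesssim\lambda(Nr^d)^\kappa\qquad(0<r\le1).$$

**Proposition 5.** A regular family satisfies
$$G(Rh)/N\lesssim\min\{1,\ R^{-2}\lambda(R)^{2\kappa}\}\qquad(R>0).\tag{10}$$
It also satisfies $\mathcal D_\alpha\lesssim N^{1-\alpha/d}$ for $0<\alpha<2$, and $e_s\lesssim N^{-s/d}$ for $d/2<s<d$.

*Proof. Step 1: small scales.* We show that
$$E(r)^2\lesssim Nr^d\qquad(0<r\le1).\tag{11}$$
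Put $r_0=N^{-1/d}$. For $r\ge r_0/8$, this follows from regularity.

Let $n(p,r)=\#(X\cap B(p,r))$. Testing with $\chi((\cdot-p)/r_0)$ gives $n(p,r_0/2)\lesssim\Delta(p,r_0)+1$, so $\int n(p,r_0/2)^2\,d\sigma\lesssim1$. Each pair of points at distance at most $r_0/4$ contributes $\gtrsim1/N$ to this integral. There are therefore $O(N)$ such pairs.

For $r\le r_0/8$ it follows that $\int n(p,r)^2\,d\sigma\lesssim Nr^d$. Since $\Delta(p,r)\le n(p,r)+N\sigma(B(p,r))$, we obtain (11).

*Step 2: Gaussians.* Let $r=Rh$. Derivatives of $e^{-|x-y|^2/r^2}$ of total order $j$ are $O(r^{-j}e^{-|x-y|/r})$. If $r\le1$, apply (5) in each variable and then Cauchy–Schwarz:
$$G(r)\lesssim r^{-2d}\iint\Delta(p,r)\Delta(p',r)e^{-|p-p'|/r}\,d\sigma(p)\,d\sigma(p')\lesssim r^{-d}E(r)^2.$$
Since $Nr^d=\omega R^d$ and $d\ge2$, regularity and (11) give (10).

If $r>1$, subtract $1$ from the kernel, which does not change $G$. The new kernel and its derivatives of order at most $2d$ are $O(r^{-2})$ on $S\times S$. Applying (5) at scale one gives $G(r)\lesssim r^{-2}\lambda(N)^{2\kappa}$. Now $R>1/h\asymp N^{1/d}$ and $h^{-2}\lesssim N$, so (10) holds again.

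The right side of (10) is integrable against $R^{\alpha-1}dR$ for $0<\alpha<2$. By (9), $\mathcal D_\alpha\lesssim N^{1-\alpha/d}$.

*Step 3: Sobolev spaces.* Let $\|f\|_{H^s}\le1$. For $L=1,2,4,\dots$, let $f_L$ be the projection of $f$ onto the degrees in $(L/2,L]$. Then $\|f_L\|_2\lesssim L^{-s}$, and $\sum_Lf_L$ converges uniformly to $f-\int f\,d\sigma$. By (7) and (11),
$$\Big|\int f\,d\nu\Big|\lesssim\sum_{L\le N^{1/d}}L^{d-s}\lambda(N/L^d)^\kappa+\sum_{L>N^{1/d}}N^{1/2}L^{d/2-s}.$$
For $d/2<s<d$, both dyadic sums are $O(N^{1-s/d})$. ∎

*Proof of Theorem 2.* Lemmas 1 and 4 give
$$\sup_p\Delta(p,r)\lesssim\lambda(Nr^d)^d\qquad(0<r\le1).\tag{12}$$
So the family is regular, and Proposition 5 applies. ∎

## 5. Proof of Theorem 1(a)

**Step 1: regularity.** The lattice $\Lambda^q$ is a diagonal image of $\Lambda$ with covolume $h^d/\omega=1/N$. By Lemma 2, uniformly in $q$ and in the box $Q$,
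$$\big|\#(\Lambda^q\cap Q)-N|Q|\big|\lesssim\lambda(N|Q|)^d.\tag{13}$$
Let $U=\bigcup_q(q\cap\Lambda^q)$. Then $|\operatorname{disc}(Q)|\lesssim\lambda(N|Q|)^d$ if $Q$ lies in one cell, and $|\operatorname{disc}(Q)|\lesssim J^d\lambda(N|Q|)^d$ in general. In particular $m:=|\#Y-N|\lesssim J^{2d}$.

By Lemma 4, the configuration $Y$ has
$$E(r)^2\lesssim(1+J^{2d+1}r)\,\lambda(Nr^d)^{2d}.$$
Adding or deleting $m$ points changes $E(r)$ by $O(mr^{d/2})$.

For each fixed $a>0$ we have $J^ar\lesssim_a\lambda(Nr^d)^a$. Indeed, the left side is bounded if $r\le N^{-1/(2d)}$, and otherwise $J\lesssim\lambda(Nr^d)$. Hence the family $X_N(\Lambda)$ is regular.

**Step 2: the local limit.** Fix $R>0$, and let constants in this step depend on $R$. We claim that
$$\frac1N\sum_{x,y\in X_N(\Lambda)}e^{-|x-y|^2/(Rh)^2}\longrightarrow\Theta_\Lambda(R).\tag{14}$$
Put $\Sigma(x)=\sum_{y\in Y}e^{-|x-y|^2/(Rh)^2}$. By (13) and Lemma 4(a), each cell contributes $O(1+N\rho^d)$ points to any ball of radius $\rho$. Summing over annuli, each cell contributes $O(1)$ to $\Sigma(x)$, for every $x\in S$. Thus $\Sigma\lesssim J^d$. Replacing $X_N(\Lambda)$ by $Y$ therefore changes the double sum by $O(mJ^d+m^2)=o(N)$.

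Call $x\in Y$ *good* if $\Phi^{-1}(B(x,\sqrt h))$ lies in one cell, and *bad* otherwise. If $x$ is bad, then $B(x,\sqrt h)\subset W(2\sqrt h)$. These balls have measure $\asymp h^{d/2}$ and overlap at most $O(J^dNh^{d/2})$ times. By Lemma 4(c), there are $O(J^{d+1}\sqrt h\,N)$ bad points. Their total contribution to $\sum_x\Sigma(x)$ is $O(J^{2d+1}\sqrt h\,N)=o(N)$.

If $x$ is good, the points outside $B(x,\sqrt h)$ contribute $O(Ne^{-1/(R^2h)})=o(1)$ to $\Sigma(x)$. The remaining points come from one cell, so $\Sigma(x)=O(1)$.

Fix $\varepsilon>0$. Let $x=\Phi(u)$ be good, with $u\in q\cap[\varepsilon,1-\varepsilon]^d$. The points of $Y$ in $B(x,\sqrt h)$ are exactly the points of that ball of the form
$$y_v=\Phi\big(u+hA(c_q)^{-1}v\big),\qquad v\in\Lambda.$$
The map $\Phi$ is a diffeomorphism near $[\varepsilon,1-\varepsilon]^d$, and $|d\Phi(u)w|=|A(u)w|$. Also $A(u)A(c_q)^{-1}\to I$ uniformly, because $J\to\infty$. Hence $|x-y_v|=(1+o(1))h|v|$ uniformly over these points, and each fixed $v$ occurs once $N$ is large. It follows that $\Sigma(x)\to\Theta_\Lambda(R)$ uniformly over such $x$.

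By Step 1, at most $2d\varepsilon N+o(N)$ points of $U$ lie outside $[\varepsilon,1-\varepsilon]^d$. Letting $N\to\infty$ and then $\varepsilon\to0$ proves (14).

**Step 3: the constant.** By (8), (10), (14) and dominated convergence, the right side of (9) tends to
$$\beta_\alpha\int_0^\infty\big(\Theta_\Lambda(R)-\pi^{d/2}R^d\big)R^{\alpha-1}\,dR=-\zeta_\Lambda(-\alpha).\tag{15}$$
To verify this equality, start from $\frac12\Gamma(z/2)\zeta_\Lambda(z)=\int_0^\infty(\Theta_\Lambda-1)R^{-z-1}\,dR$ for $z>d$. The right side equals
$$\int_0^1(\Theta_\Lambda-1)R^{-z-1}\,dR+\int_1^\infty(\Theta_\Lambda-\pi^{d/2}R^d)R^{-z-1}\,dR+\frac{\pi^{d/2}}{z-d}-\frac1z.$$
Both integrals are entire in $z$, the second by Poisson summation. At $z=-\alpha$, the last two terms sum to $\int_0^1(1-\pi^{d/2}R^d)R^{\alpha-1}\,dR$. Finally, $\frac12\Gamma(-\alpha/2)=-1/\beta_\alpha$. ∎

## 6. Proof of Theorem 1(b)

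The upper bound is part (a). For the lower bound we apply (UO) to each Gaussian in (9). Petrache and Serfaty [PS] used a related passage from Gaussians to long-range energies in Euclidean space.

**Cutting and repacking the sphere.** Fix $\varepsilon>0$, and let $Q\subset\mathbb R^d$ be a cube of side $(1+\varepsilon)\omega^{1/d}$. We claim that there are a finite partition $S=\bigcup S_i$, maps $T_i:S_i\to Q$ and a number $b>0$ such that:

- $|T_ix-T_iy|\ge|x-y|$ for $x,y\in S_i$;
- the images $T_iS_i$ are at distance at least $b$ from each other and from $\partial Q$.

Let $\varepsilon'>0$. Cover $S$ by finitely many small compact sets with overlaps of measure zero. Project each set orthogonally to the tangent space at one of its points, and dilate by $1+\varepsilon'$. If the sets are small enough, these maps do not decrease distances. Their images are compact, with total volume at most $(1+\varepsilon')^d\omega$.

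For small $a$, the images can be covered by grid cubes of side $a$, using in total $n\le(1+2\varepsilon')^d\omega a^{-d}$ cubes. Subdivide the sets accordingly and make the pieces disjoint. Translate the $n$ cubes to the centres of distinct slots in a cubical array of $\lceil n^{1/d}\rceil^d$ slots of side $(1+\varepsilon')a$. For small $\varepsilon'$ and $a$, the array fits in $Q$. This proves the claim.

**Applying (UO).** Let $X_N$ be arbitrary $N$-point configurations. Map $X_N$ into $Q$ by the $T_i$ and extend periodically. The result has density $((1+\varepsilon)h)^{-d}$.

By continuity, (UO) also holds with repeated points. After rescaling, it shows that the mean energy of this periodic configuration for the kernel $e^{-|x-y|^2/(Rh)^2}$ is at least $\Theta_{\Lambda_d}(R/(1+\varepsilon))$.

Pairs in the same copy of the same piece are at least as far apart as they were on $S$. All other pairs are at distance at least $b$, and contribute $O_{\varepsilon,R}(Ne^{-b^2/(2R^2h^2)})=o(1)$ to the mean. Therefore
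$$\liminf_{N\to\infty}\frac1N\sum_{x,y\in X_N}e^{-|x-y|^2/(Rh)^2}\ge\Theta_{\Lambda_d}\big(R/(1+\varepsilon)\big).$$
Letting $\varepsilon\to0$ and using (8), we get
$$\liminf_{N\to\infty}G(Rh)/N\ge\Theta_{\Lambda_d}(R)-\pi^{d/2}R^d\qquad(R>0).$$
Since $G\ge0$, Fatou's lemma applies to (9). Together with (15), it gives the lower bound in (1). ∎

## 7. Proof of Theorem 3

As in [BRV], we move the points along polynomial vector fields. We replace the degree argument by a contraction estimate.

Let $0<c\le1/10$ be a small constant depending only on $d$, fixed below. Let $t$ be the largest power of two with $th\le c$. For the finitely many $N$ with $h>c$, leave $Z_N$ unchanged. Put $K=K_{2t,\eta}$.

**The recursion.** Start from $x_i^0=z_i$ and
$$w_0(y)=-\frac1N\sum_{i=1}^N\sum_{\ell\ge1}\frac{\eta(\ell/t)}{\ell(\ell+d-1)}\nabla_y\mathcal Z_\ell(z_i\cdot y).$$
Given points $x_i^k$ and a field $w_k:S\to\mathbb R^{d+1}$, let $v_k(x)=w_k(x)-(x\cdot w_k(x))x$ be its tangential part. Let $\gamma_i$ be the geodesic with $\gamma_i(0)=x_i^k$ and $\gamma_i'(0)=v_k(x_i^k)$. Define
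$$x_i^{k+1}=\gamma_i(1),\qquad w_{k+1}(y)=\int K(x,y)v_k(x)\,d\sigma(x)-\frac1N\sum_i\int_0^1K(\gamma_i(\tau),y)\,\gamma_i'(\tau)\,d\tau.$$
Set $Z_N^k=\{x_1^k,\dots,x_N^k\}$.

The components of $w_k$ lie in $\Pi_{4t}$, a space of dimension $O(N)$. All the integrals are integrals of polynomials or trigonometric polynomials. This gives the stated cost per step.

**Step 1: $w_k$ represents the integration error.** We claim that
$$\int P\,d\sigma-\frac1N\sum_iP(x_i^k)=\int\nabla P\cdot w_k\,d\sigma\qquad(P\in\Pi_t).\tag{16}$$
For $k=0$, integrate by parts and use that $\ell(\ell+d-1)$ is the Laplace eigenvalue in degree $\ell$.

The components of $\nabla P$ lie in $\Pi_{t+1}$, so $K$ reproduces them. Also $\nabla P\cdot v_k=\nabla P\cdot w_k$, since $\nabla P$ is tangent. Hence
$$\int\nabla P\cdot w_{k+1}\,d\sigma=\int\nabla P\cdot w_k\,d\sigma-\frac1N\sum_i\big(P(x_i^{k+1})-P(x_i^k)\big),$$
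and (16) follows by induction.

**Step 2: the initial field is small.** Put $m_k=\sup|w_k|$. By (7), (12) and $d\ge2$,
$$\Big|\int P\,d\sigma-\frac1N\sum_iP(z_i)\Big|\lesssim\frac{L^d}N\lambda(N/L^d)^d\|P\|_1\lesssim(Lh)^{3/2}\|P\|_1\tag{17}$$
whenever $P\in\Pi_L$ and $Lh\le1$.

Define
$$\psi_L(u)=\frac{\eta(u)-\eta(2u)}{u\,(u+(d-1)/L)}.$$
These functions are supported in $[1/2,2]$, and their derivatives are bounded uniformly in $L\ge1$. For $\ell\ge1$, telescoping gives
$$\frac{\eta(\ell/t)}{\ell(\ell+d-1)}=\sum_{L=1,2,4,\dots,t}L^{-2}\psi_L(\ell/L).$$
For fixed $y$, the function $x\mapsto\nabla_yK_{L,\psi_L}(x,y)$ has mean zero and components in $\Pi_{2L}$. By (6), its $L^1$ norm is $O(L)$. So (17) gives
$$m_0\lesssim\sum_{L=1,2,4,\dots,t}L^{-1}(Lh)^{3/2}\lesssim h(th)^{1/2}.$$
For small $c$, therefore, $m_0\le h$.

**Step 3: contraction.** Suppose that $m_j\le2^{-j}h$ for all $j\le k$. Then the current arc $\gamma_i$ stays within geodesic distance $2h$ of $z_i$.

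Fix $y$ and put $F(x)=K(x,y)v_k(x)$. Its components lie in $\Pi_{8t+2}$. Bernstein's inequality gives $|\nabla v_k|\lesssim tm_k$. With (6), this yields
$$\|F\|_1\lesssim m_k,\qquad|\nabla F(x)|\lesssim tm_kM_t(x,y).$$
Also $|\gamma_i''|\le m_k^2$, so
$$|\gamma_i'(\tau)-v_k(\gamma_i(\tau))|\lesssim tm_k^2\le th\,m_k.$$
Combining these bounds, for $0\le\tau\le1$,
$$\big|K(\gamma_i(\tau),y)\gamma_i'(\tau)-F(z_i)\big|\lesssim th\,m_k\,M_t(z_i,y).$$

By Lemmas 1 and 4(a), a ball of radius $\rho\ge h$ contains $O(N\rho^d)$ of the points $z_i$. Summing over dyadic annuli gives $N^{-1}\sum_iM_t(z_i,y)\lesssim1$. Using (17) for $F$, we conclude that
$$|w_{k+1}(y)|\le\Big|\int F\,d\sigma-\frac1N\sum_iF(z_i)\Big|+O(th\,m_k)\le C\,th\,m_k,$$
where $C$ depends only on $d$. Fix $c$ small enough for Step 2 and with $Cc\le1/2$. Then $m_k\le2^{-k}h$ for all $k$.

**Step 4: conclusion.** Each $x_i^k$ converges to a point $x_i^\infty$, with $|x_i^k-x_i^\infty|\le2^{1-k}h$. By (16), the limit integrates $\Pi_t$ exactly, so it is a spherical $t$-design. Since $t>c/(2h)$, this proves (b) with $c_d=c/(2\omega^{1/d})$.

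For (a), let $\|f\|_{H^s}\le1$ with $s>d/2$, and let $P$ be the projection of $f$ onto $\Pi_t$. Since $s>1$, we have $\|\nabla P\|_1\lesssim1$. By (16), the integration error for $P$ is $O(2^{-k}h)$. This is $O(N^{-s/d})$ when $k\ge\log^2N$.

Every point has moved by at most $2h$. So for $L>t$, each ball of radius $1/L\lesssim h$ contains $O(1)$ points of $Z_N^k$. For this configuration,
$$\int n(p,1/L)^2\,d\sigma\lesssim\int n(p,1/L)\,d\sigma\lesssim NL^{-d},$$
and hence $E(1/L)^2\lesssim NL^{-d}$. By (7), the integration error for $f-P=\sum_{L>t}f_L$ is
$$\lesssim N^{-1/2}\sum_{L=2t,4t,\dots}L^{d/2-s}\lesssim N^{-s/d}.\qquad∎$$

## References

- [BB] D. Bilyk, J. S. Brauchart, *On the lower bounds for the spherical cap discrepancy*, arXiv:2502.15984.
- [BD] J. S. Brauchart, J. Dick, *Quasi-Monte Carlo rules for numerical integration over the unit sphere $\mathbb S^2$*, arXiv:1101.5450.
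- [Be] J. Beck, *Sums of distances between points on a sphere*, Mathematika 31 (1984).
- [BGHM] C. Beltrán, C. Giannitsi, D. P. Hardin, R. W. Matzke, *Asymptotics for Riesz and logarithmic energy on compact submanifolds*, arXiv:2612.00172.
- [BHS] J. S. Brauchart, D. P. Hardin, E. B. Saff, *The next-order term for optimal Riesz and logarithmic energy asymptotics on the sphere*, arXiv:1202.4037.
- [BMO] C. Beltrán, J. Marzo, J. Ortega-Cerdà, *A set of points with optimal $L^2$ spherical cap discrepancy*, arXiv:2609.27708.
- [Br] J. S. Brauchart, *Optimal discrete Riesz energy and discrepancy*, arXiv:1103.3088.
- [BRV] A. Bondarenko, D. Radchenko, M. Viazovska, *Optimal asymptotic bounds for spherical designs*, Ann. of Math. 178 (2013).
- [BS] L. Bétermin, E. Sandier, *Renormalized energy and asymptotic expansion of optimal logarithmic energy on the sphere*, Constr. Approx. 47 (2018).
- [BSSW] J. S. Brauchart, E. B. Saff, I. H. Sloan, R. S. Womersley, *QMC designs: optimal order quasi Monte Carlo integration schemes on the sphere*, Math. Comp. 83 (2014).
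- [CKMRV] H. Cohn, A. Kumar, S. D. Miller, D. Radchenko, M. Viazovska, *Universal optimality of the $E_8$ and Leech lattices and interpolation formulas*, Ann. of Math. 196 (2022).
- [DX] F. Dai, Y. Xu, *Approximation Theory and Harmonic Analysis on Spheres and Balls*, Springer, 2013.
- [Ha] J. H. Halton, *On the efficiency of certain quasi-random sequences of points in evaluating multi-dimensional integrals*, Numer. Math. 2 (1960).
- [Ka] R. Kabra et al., *A linear-time construction on $\mathbb S^2$ achieving a sublinear energy gap on Smale's seventh problem*, arXiv:2611.15783.
- [O1] OpenAI, *Universal optimality of the triangular lattice*, preprint, September 2026, github.com/openai/math.
- [O2] OpenAI, *Triangular minimality for planar Coulomb renormalized energy*, preprint, September 2026, github.com/openai/math.
- [PS] M. Petrache, S. Serfaty, *Crystallization for Coulomb and Riesz interactions as a consequence of the Cohn–Kumar conjecture*, Proc. Amer. Math. Soc. 148 (2020).
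- [Sk] M. M. Skriganov, *Constructions of uniform distributions in terms of geometry of numbers*, Algebra i Analiz 6 (1994).
- [St] K. B. Stolarsky, *Sums of distances between points on a sphere II*, Proc. Amer. Math. Soc. 41 (1973).
- [Ste] S. Steinerberger, *A set of points on the sphere with small Riesz energy*, arXiv:2607.08049.
- [Wa] G. Wagner, *On means of distances on the surface of a sphere*, I and II, Pacific J. Math. 144 (1990) and 154 (1992).
- [WZ] H.-N. Wu, X. Zhuang, *Nested QMC designs on spheres*, arXiv:2609.15767.
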